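\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\filt}{\mathscr{F}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\hn}{\hat{\mathbf{n}}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}
\title[Nonlinear SHE in $d=2$ at fixed coupling]{Super-Brownian limit of a nonlinear stochastic heat equation in dimension two at fixed coupling}
\author{Claude}
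\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-scale behavior of a nonlinear stochastic heat equation in the plane when the noise is not attenuated. The noise is white in time and smooth in space. The coefficient is any Lipschitz function that vanishes linearly at zero and satisfies sublinear power bounds at infinity. We prove that the diffusively rescaled solution, measured in units of an effective branching rate, converges to super-Brownian motion. At higher densities the fluctuations are of Edwards--Wilkinson type, and at lower densities the mass collects in rare super-Brownian clusters. For constant initial data and a coefficient of order $u^\rho$, the three regimes correspond to $\rho=\frac12$, $\rho<\frac12$ and $\rho>\frac12$. For regularly varying coefficients we find the exact asymptotics of the branching rate.
\end{abstract}
\maketitle

\section{Introduction}
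\subsection{Main result}
We consider the nonlinear stochastic heat equation (SHE) on $[0,\infty)\times\R^2$
\begin{equation}\label{eq:she}
\partial_t u^\eps=\tfrac12\Delta u^\eps+\sigma(u^\eps)\,\dd W_{\phi^\eps},\qquad u^\eps(0,x)=m_\eps\,\mu(x).
\end{equation}
The noise is $\dd W_{\phi^\eps}=\phi^\eps*\dd W$, where $\dd W$ is a space-time white noise, $\phi^\eps=\eps^{-2}\phi(\cdot/\eps)$, and $0\le\phi\in C_c^\infty(\R^2)$ has integral one. Its spatial covariance is denoted by $R^\eps$. The profile $\mu:\R^2\to[0,1]$ is measurable and the density $m_\eps$ is a positive number. Solutions are mild solutions in the It\^o--Walsh sense.

The noise in \eqref{eq:she} carries no factor $(\log\eps^{-1})^{-1/2}$. Thus $u^\eps(t,x)$ has the law of $u(t/\eps^2,x/\eps)$, where $u$ solves one fixed equation, the one with $\eps=1$.

Throughout, $\sigma:[0,\infty)\to[0,\infty)$ is Lipschitz, $\sigma(0)=0$, and there are $C_0<\infty$ and $\kappa\in(0,1)$ such that
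\begin{equation}\label{eq:H}\tag{H}
\inf_{0<u\le1}\frac{\sigma(u)}{u}>0,\qquad \frac1{C_0}\le\frac{\sigma(y)}{\sigma(x)}\le C_0\Big(\frac yx\Big)^{1-\kappa}\quad\text{for }1\le x\le y.
\end{equation}
Every Lipschitz $\sigma$ with $\sigma(u)\asymp u\wedge u^\rho$ for some $\rho\in[0,1)$ qualifies. Examples are $\tanh u$, $u\wedge u^{2/3}$ and $(u\wedge1)(2+\sin u)$. No smallness is assumed.

Two scales govern the solution. The \emph{height} $\lambda_\eps$ is the largest solution of
\begin{equation}\label{eq:lambda}
\frac{\sigma(\lambda)^2}{\lambda^2}=\frac{2\pi}{\log\eps^{-1}}.
\end{equation}
The \emph{effective branching rate} is defined through the solution $u^\eps_\flat$ with initial condition $1$:
\begin{equation}\label{eq:b}
b_\eps=\int_0^1\!\int_{\R^2}R^\eps(y)\,\E\big[\sigma(u^\eps_\flat(t,0))\,\sigma(u^\eps_\flat(t,y))\big]\,\dd y\,\dd t.
\end{equation}

We recall the limit. Let $\mathcal M$ be the space of Radon measures on $\R^2$ with the vague topology. Given $0<t_1<\dots<t_n\le T$ and $0\le g_i\in C_c^\infty(\R^2)$, let $\Psi\ge0$ be the bounded solution of
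\begin{equation}\label{eq:loglaplace}
\partial_t\Psi+\tfrac12\Delta\Psi=\tfrac12\Psi^2\ \ (t\ne t_i),\qquad \Psi_{t_i-}=\Psi_{t_i}+g_i,\qquad \Psi_t=0\ \ (t\ge t_n).
\end{equation}
Super-Brownian motion is the continuous $\mathcal M$-valued process $X$ with $\E\exp(-\sum_i\langle X_{t_i},g_i\rangle)=\exp(-\langle X_0,\Psi_0\rangle)$; see \cite{Isc,Per}.

\begin{theorem}\label{thm:sbm}
We have $b_\eps\asymp\lambda_\eps/\log\eps^{-1}$ as $\eps\to0$. If $m_\eps/b_\eps\to m_*\in(0,\infty)$, then for every $T>0$ the process
\[
X^\eps_t(\dd x)=b_\eps^{-1}u^\eps(t,x)\,\dd x
\]
converges in law in $C([0,T];\mathcal M)$ to super-Brownian motion started from $m_*\mu(x)\,\dd x$.
\end{theorem}

The same rate describes the densities above and below $b_\eps$. We write $P_t$ for the heat semigroup and $G_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ for its kernel.

\begin{theorem}\label{thm:other}
Suppose that $m_\eps\ge(\log\eps^{-1})^{-N}$ for some $N$, and that $m_\eps/\lambda_\eps\to0$.
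\begin{enumerate}
\item[(i)] If $m_\eps/b_\eps\to\infty$, then for $g\in C_c^\infty(\R^2)$ the process $(m_\eps b_\eps)^{-1/2}\langle u^\eps_t-m_\eps P_t\mu,g\rangle$ converges in law in $C([0,T])$ to $\langle U_t,g\rangle$, where
\[
\partial_tU=\tfrac12\Delta U+\sqrt{P_t\mu}\;\dd W,\qquad U_0=0.
\]
\item[(ii)] If $m_\eps/b_\eps\to0$, then $m_\eps^{-1}\langle u_t^\eps,g\rangle\to0$ in probability for $t>0$ and $g\in C_c^\infty(\R^2)$, and
\[
\frac{b_\eps}{m_\eps}\,\E\Big[1-\exp\Big(-\sum_i\langle X^\eps_{t_i},g_i\rangle\Big)\Big]\to\langle\mu,\Psi_0\rangle.
\]
\end{enumerate}
\end{theorem}

The limit in (ii) is the Laplace functional of the canonical measure of super-Brownian motion, that is, of a single cluster. Our third result computes $b_\eps$.

\begin{theorem}\label{thm:rate}
Suppose in addition that $\sigma$ is regularly varying at infinity with index $\rho\in[0,1)$. Then
\[
b_\eps\sim 2\pi c_\rho\,\lambda_\eps/\log\eps^{-1},\qquad c_\rho=h'(0),
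\]
where $h\in C^2([0,\infty))$ is the unique solution, positive on $(0,\infty)$, of
\begin{equation}\label{eq:ode}
(1-\rho)\,hh''=2\rho\,h-yh',\qquad h(0)=0,\quad h'(0)>0,\quad \lim_{y\to\infty}y^{-2\rho}h(y)=1.
\end{equation}
In particular $c_{1/2}=1$. If $\sigma(u)\sim\beta u^\rho$, then $b_\eps\sim c_\rho\beta^2\big(\tfrac{\beta^2}{2\pi}\log\eps^{-1}\big)^{\frac{2\rho-1}{2-2\rho}}$.
\end{theorem}

For the initial condition $1$ and $\sigma(u)\sim\beta u^\rho$, the three theorems give the following picture.
\begin{itemize}
\item If $\rho<\frac12$, the field $u^\eps-1$ has Edwards--Wilkinson fluctuations of size $(\log\eps^{-1})^{-\frac{1-2\rho}{4-4\rho}}$. For bounded $\sigma$ the exponent is $-\frac14$.
\item If $\rho=\frac12$, then $u^\eps$ converges, with no centering or rescaling, to super-Brownian motion with branching rate $\beta^2$ started from Lebesgue measure.
\item If $\rho>\frac12$, then $u^\eps$ dies out locally, and its mean is carried by rare super-Brownian clusters with mass of order $(\log\eps^{-1})^{\frac{2\rho-1}{2-2\rho}}$.
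\end{itemize}

\subsection{Context}
Dimension two is critical for the SHE, and its scaling limits have been studied with the noise multiplied by $\beta(\log\eps^{-1})^{-1/2}$. For $\sigma(u)=u$, Caravenna, Sun and Zygouras \cite{CSZ17} found a transition at $\beta=\sqrt{2\pi}$, with Gaussian fluctuations below it. At the transition the limit is the critical stochastic heat flow \cite{CSZ23,Tsa}.

For nonlinear $\sigma$, Dunlap and Gu \cite{DGu} described the pointwise statistics by a forward-backward SDE. It is associated with the renormalization flow
\begin{equation}\label{eq:flow}
\partial_qH=\tfrac12H\,\partial_z^2H,
\end{equation}
in which $q$ is a logarithmic scale. The starting point of the present paper is the work of Tao \cite{Tao}, who proved Edwards--Wilkinson fluctuations for small $\beta\Lip(\sigma)$. Dunlap and Graham developed the theory of \eqref{eq:flow} in \cite{DGr23} and extended Tao's theorem to their $L^2$-subcritical regime in \cite{DGr24}. Noises with critical long-range correlations are studied in \cite{DHL,CD}.

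Much less is known about critical SPDEs at fixed coupling. Cannizzaro, Moulard and Toninelli \cite{CMT} obtained a full scaling limit for the stochastic Burgers equation, and \cite{CKM} extends it to general nonlinearities. These works use an explicit Gaussian invariant measure, and their limits are Gaussian. We know of no earlier scaling limit for \eqref{eq:she}, which has neither such a measure nor a dual process.

The closest precedents for Theorem~\ref{thm:sbm} come from population models. Cox, Durrett and Perkins \cite{CDP} proved that rescaled voter models converge to super-Brownian motion, and Cox and Klenke \cite{CK} did so for lattice diffusions of Fisher--Wright type. In those models the state at a site is bounded, whereas our height $\lambda_\eps$ diverges and is selected by the dynamics. Unbounded states were studied by Baillon, Cl\'ement, Greven and den Hollander \cite{BCGH} in the hierarchical mean-field limit of Dawson and Greven \cite{DG93}, where one renormalization step is an explicit transformation. They found that linear diffusion functions are attracting and considered regularly varying ones. Our theorems establish this kind of universality in the Euclidean plane.

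\subsubsection{The method}
Dividing \eqref{eq:she} by $\lambda_\eps$ produces an attenuated equation, but one to which \cite{DGu,Tao,DGr24} do not apply. The new coefficient has a diverging Lipschitz constant, and under \eqref{eq:H} it need not converge. Moreover the new initial density tends to zero, so every error must be small relative to the mass.

As in \cite{CDP}, we show that the quadratic variation of the solution is asymptotically proportional to its mass. There are three steps. First, a weak-type inequality, modeled on Burkholder's \cite{Bur}, shows that the mass sits at heights of order $\lambda_\eps$. Second, a sum rule identifies the quadratic variation in a box with the empirical variance of the solution there. A coupling argument, in the spirit of attractive particle systems \cite{Lig,Rez}, shows that the empirical second moment is a nondecreasing function of the local density. Third, we view the solution from a typical unit of mass. The branching rate seen from there is a martingale in the scale, and monotonicity forces it to be deterministic at large scales. The martingales $Z_\tau$ below and the flow \eqref{eq:flow} come from \cite{DGu,DGr23}. The martingale central limit theorem is used as in \cite{DGr24}.

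\subsubsection{What remains open}
We do not treat coefficients of index $\rho=1$, such as $u/\log u$ at infinity, or coefficients that vanish faster than linearly at zero. We also do not treat initial densities that are polynomially small in $\eps$.

\subsection{Organization of the paper}
Section~\ref{s:pre} contains the moment bounds and the sum rule. Section~\ref{s:rate} shows that the branching rate is asymptotically constant. Theorems~\ref{thm:sbm} and~\ref{thm:other} are proved in Section~\ref{s:limits}, and Theorem~\ref{thm:rate} in Section~\ref{s:exact}.

\section{Preliminaries}\label{s:pre}
\subsection{Scaling}
Fix an integer $T\ge1$, and let $m_\eps$ satisfy the hypotheses in the first sentence of Theorem~\ref{thm:other}. Put
\[
\gamma=\sqrt{2\pi/\log\eps^{-1}},\qquad v=u^\eps/\lambda_\eps,\qquad a=m_\eps/\lambda_\eps,\qquad \sigma_\eps(z)=\sigma(\lambda_\eps z)/\sigma(\lambda_\eps).
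\]
By \eqref{eq:lambda},
\begin{equation}\label{eq:v}
\partial_tv=\tfrac12\Delta v+\gamma\,\sigma_\eps(v)\,\dd W_{\phi^\eps},\qquad \bar v(t,x):=\E v(t,x)=aP_t\mu(x)\le a.
\end{equation}
The solution exists, is unique and nonnegative, and has locally bounded moments of all orders; see \cite{Dal} and Lemma~\ref{le:tanaka}.

Condition \eqref{eq:H} gives $c\gamma^{-1}\le\lambda_\eps\le C\gamma^{-1/\kappa}$. After enlarging $N$ we therefore have $\gamma^N\le a\to0$, both for $u^\eps$ and for $u^\eps_\flat$. We set
\[
\LL=\log\gamma^{-1},\qquad \theta=\gamma^{4N+8},\qquad\text{so that}\quad \theta^{1/4}\le\gamma^2a,\quad\log\theta^{-1}\le C\LL.
\]
Constants may depend on $\sigma,\phi,T,N$, and $\eps$ is always small. Also by \eqref{eq:H},
\begin{equation}\label{eq:sigma}
\sigma_\eps(z)\le C(1+z^{1-\kappa})\ \ (z\ge0),\qquad z\le C(\gamma+z^\kappa)\,\sigma_\eps(z)\ \ (z\le1),
\end{equation}
and $\Lip(\gamma\sigma_\eps)=\Lip(\sigma)$. In particular $\sigma_\eps(z)\le C_\eta+\eta z$ for every $\eta>0$.

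Let $Kf(y)=\int\phi^\eps(y'-y)f(y')\,\dd y'$, so that $\int f\,\dd W_{\phi^\eps}=\int Kf\,\dd W$. Define
\[
S=K\sigma_\eps(v),\qquad\Sigma=S^2.
\]
The fields $\sigma_\eps(v)$, $S$ and $\Sigma$ are set to zero at negative times. If $\Sigma_\flat$ corresponds to $u_\flat^\eps$, then \eqref{eq:b} reads
\begin{equation}\label{eq:ceps}
b_\eps=c_\eps\gamma^2\lambda_\eps,\qquad c_\eps:=\lambda_\eps\int_0^1\E\Sigma_\flat(t,0)\,\dd t.
\end{equation}

For a square $\square=k+[0,1)^2$ with $k\in\mathbb Z^2$, and a random field $Y$, let
\[
\mm_\square(Y)=\int_0^T\!\!\int_\square\E Y(t,x)\,\dd x\,\dd t,\qquad\|Y\|=\sup_\square\mm_\square(|Y|).
\]
We regard $\mm_\square$ as a measure. Convolution with a kernel $k$ supported on nonnegative times increases $\|\cdot\|$ by a factor of at most $4\int|k|$. Any term whose norm is $O(\theta^{1/4})$ is $O(\gamma^2a)$.

\subsection{The basic martingales}
Let $(\filt_t)$ be the filtration of the noise, taken trivial for $t\le0$, and put
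\[
Z_\tau(t,x)=\E[v(t,x)\mid\filt_{t-\tau}].
\]
This equals $P_\tau v_{t-\tau}(x)$ if $\tau\le t$, and $\bar v(t,x)$ otherwise. As $\tau$ decreases it is a continuous martingale, and its quadratic variation has density
\[
\Gamma_r(t,x)=\gamma^2\int\big[K\big(G_r(x-\cdot)\sigma_\eps(v_{t-r})\big)(y)\big]^2\dd y.
\]
We use three bounds on $\Gamma_r$. For all $r>0$, since $2xy\le x^2+y^2$,
\begin{equation}\label{eq:G1}
\Gamma_r\le\gamma^2k_r*\sigma_\eps(v_{t-r})^2(x),\qquad k_r=G_r\,(R^\eps*G_r),\qquad\int k_r\le\frac C{r+\eps^2}.
\end{equation}
For $r\ge\eps^2$ and $|y-y'|\le C\eps$ we have $|G_r(y')-G_r(y)|\le C\eps r^{-1/2}G_{2r}(y)$, and $G_r^2=G_{r/2}/(4\pi r)$. Since $\sigma_\eps\ge0$, it follows that for $r\ge\eps^2$
\begin{align}
\Big|\Gamma_r-\frac{\gamma^2}{4\pi r}P_{r/2}\Sigma_{t-r}(x)\Big|&\le\frac{C\gamma^2\eps}{r^{3/2}}P_r\Sigma_{t-r}(x),\label{eq:G2}\\
\Gamma_r&\ge\frac{c\gamma^2}{r^2}\int_{|y-x|\le\sqrt r}\Sigma(t-r,y)\,\dd y.\label{eq:G3}
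\end{align}

Suppose that a stochastic integral $I(t,x)$ has quadratic variation at most $k*Y(t,x)$, for a space-time kernel $k\ge0$. The Burkholder--Davis--Gundy and Jensen inequalities give, for $p\ge2$,
\begin{equation}\label{eq:bdg}
\E|I|^p\le C\Big(\int k\Big)^{p/2-1}k*\E Y^{p/2},\qquad \big\||I|^p\big\|\le C\Big(\int k\Big)^{p/2}\|Y^{p/2}\|.
\end{equation}
The kernel in \eqref{eq:G1} has total mass $\gamma^2\int_0^{T+1}\!\int k_r\le C$. Using $\sigma_\eps(z)\le C_\eta+\eta z$ with small $\eta$, we see that any solution $v'$ of the equation in \eqref{eq:v} with initial data in $[0,\Lambda]$ satisfies
\begin{equation}\label{eq:abs}
\sup_{t\le T+1,\;x}\E v'(t,x)^p\le C_{p,\Lambda}\qquad\text{for all }p\ge2.
\end{equation}

\subsection{Moment bounds}
We need bounds that are proportional to the mass $a$. They all follow from the next lemma.

\begin{lemma}\label{le:weak}
For all $z>0$ and all $\square$, we have $\mm_\square\{S>z\}\le Ca/z$.
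\end{lemma}
\begin{proof}
Let $f(y)=zy-z^2(1-e^{-y/z})$, so that $0\le f(y)\le zy$ and $f''(y)=e^{-y/z}$. It\^o's formula gives
\begin{equation}\label{eq:occupation}
\E\int_0^tf''(Z_r(t,x))\,\Gamma_r(t,x)\,\dd r\le2\E f(v(t,x))\le2za.
\end{equation}
Put $v^*(s,y)=\sup_{0<r\le2}P_rv_s(y)$. If $|x-y|\le\sqrt r\le1$, then $G_r(x-\cdot)\le CG_{2r}(y-\cdot)$, and so $Z_r(t,x)\le Cv^*(t-r,y)$. Hence $f''(Z_r(t,x))\ge c$ on $\{v^*(t-r,y)\le z\}$.

Insert \eqref{eq:G3} in \eqref{eq:occupation}, and integrate over $t\le T+1$ and over $x$ within distance one of $\square$. By Fubini's theorem,
\[
\gamma^2\int_{\eps^2}^1\frac{\dd r}r\cdot\mm_\square\big(\Sigma\1_{v^*\le z}\big)\le Cza.
\]
The first factor equals $4\pi$. Therefore $\mm_\square\{S>z,\ v^*\le z\}\le Ca/z$.

For $r\le2$ we have $G_r(y)\le Ce^{-|y|}G_{2r}(y)$. Fix $x_0\in\square$. On $\square$, the function $v^*(s,\cdot)$ is then at most a constant times the Hardy--Littlewood maximal function of $v_se^{-|\cdot-x_0|}$. The weak $(1,1)$ inequality gives $\mm_\square\{v^*>z\}\le Ca/z$.
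\end{proof}

\begin{lemma}\label{le:moments}
For $p\in[2,4]$ we have $\|v^p\|+\|S^p\|\le Ca$ and $\|\sigma_\eps(v)\|+\|\sigma_\eps(v)^p\|\le Ca\LL$.
\end{lemma}
\begin{proof}
On $\{S\ge2C_\eta\}$ we have $S\le2\eta Kv$. Lemma~\ref{le:weak} therefore gives
\[
\|S\|\le Ca\log(1/a)\le Ca\LL,\qquad\|S^p\|\le C'_\eta a+C\eta^p\|v^p\|.
\]
Since $\|\sigma_\eps(v)\|\le C\|S\|$ and $\sigma_\eps(z)^p\le C\sigma_\eps(z)+Cz^p$, we also get $\|\sigma_\eps(v)^p\|\le Ca\LL+C\|v^p\|$.

Write $v=\bar v+(Z_{\eps^2}-\bar v)+(v-Z_{\eps^2})$. Apply \eqref{eq:bdg} with \eqref{eq:G2} to the second term, and with \eqref{eq:G1} to the third. This yields
\[
\|v^p\|\le Ca^p+C\|S^p\|+C\gamma^p\|\sigma_\eps(v)^p\|\le C''_\eta a+C(\eta^p+\gamma^p)\|v^p\|.
\]
The last term can be absorbed when $\eta$ is small.
\end{proof}

\begin{lemma}\label{le:incr}
Let $p\in[2,4]$. For $0\le\tau\le\tau'$,
\begin{equation}\label{eq:I1}
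\big\||Z_{\tau'}-Z_\tau|^p\big\|\le C\Big(\gamma^2\log\frac{\tau'+\eps^2}{\tau+\eps^2}\Big)^{p/2}a\LL.
\end{equation}
If $0<\tau\le\ell^2$, $0\le s\le\ell^2$ and $|y|\le\ell$, then
\begin{equation}\label{eq:I2}
\big\|\1_{t\ge s}|Z_\tau(t,x)-Z_\tau(t-s,x-y)|^p\big\|\le C\Big(\gamma^2\log\frac{e\ell^2}{\tau}\Big)^{p/2}a\LL+Ca\ell.
\end{equation}
In particular, the oscillation $O(t,x)=\int\phi^\eps(y-x)|v(t,y)-v(t,x)|\,\dd y$ satisfies $\|O^2\|\le C\gamma^2\LL a$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eq:G1}, \eqref{eq:bdg} and Lemma~\ref{le:moments}.

In the second, the difference of the means is at most $Ca\min(1,\ell/\sqrt t)$. The rest is a stochastic integral with kernel
\[
k(r,\cdot)=G_r\1_{r\ge\tau}-G_{r-s}(\cdot-y)\1_{r-s\ge\tau}.
\]
Since $K$ is a contraction on $L^2$, its quadratic variation is at most $\gamma^2k^2*\sigma_\eps(v)^2$. The range $r\le2\ell^2$ contributes at most $C\log(e\ell^2/\tau)$ to $\iint k^2$. For $r\ge2\ell^2$ we have $\int k(r,\cdot)^2\le C\ell^2/r^2$. Now apply \eqref{eq:bdg}.

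The bound on $O$ follows by comparing $v$ with $Z_{\eps^2}$ and taking $\ell=C\eps$.
\end{proof}

The next lemma says that small values carry little of the mass.

\begin{lemma}\label{le:small}
For $0<\delta\le\frac12$ we have $\limsup_{\eps\to0}a^{-1}\|v\1_{v\le\delta}\|\le C\delta^\kappa$.
\end{lemma}
\begin{proof}
On $\{v\le\gamma^{1/2}\}$, \eqref{eq:sigma} gives $v\le C\gamma^{\kappa/2}\sigma_\eps(v)$. On $\{v\ge\gamma^{1/2},\ O\ge v/4\}$ we have $v\le16\gamma^{-1/2}O^2$. Both sets contribute $o(a)$.

On the rest of $\{v\le\delta\}$, at least half of the mass of $\phi^\eps(\cdot-x)$ lies where $|v(t,\cdot)-v(t,x)|\le v(t,x)/2$. By \eqref{eq:sigma}, this implies $S\ge cv^{1-\kappa}$. By Lemma~\ref{le:weak}, this set contributes at most
\[
\int_0^\delta\mm_\square\{S\ge cz^{1-\kappa}\}\,\dd z\le Ca\delta^\kappa.\qedhere
\]
\end{proof}

\subsection{Averages over boxes}
Choose dyadic lengths $\ell_1<\dots<\ell_J$ with $\ell_J\in(\theta/2,\theta]$, in such a way that
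\[
q_0=0,\qquad q_j=\frac{\gamma^2}{2\pi}\log\frac{\ell_j}\eps\quad(j\ge1)
\]
satisfy $\gamma\le d_j:=q_{j+1}-q_j\le3\gamma$. Then $J\le1/\gamma$ and $q_J=1-O(\gamma^2\LL)$.

For $j\ge1$, tile $[0,T)\times\R^2$ by dyadic boxes of size $\ell_j^2\times\ell_j\times\ell_j$, and let $\A_j$ denote averaging over these boxes. Let $\A_0$ be the identity. For each $\mm_\square$, the $\A_j$ are conditional expectations with respect to a decreasing family of $\sigma$-fields $\mathscr G_j$. We write
\[
V_j=\A_jv,\qquad M_j=\A_j\Sigma,\qquad\tau_j=\theta\ell_j^2\ge\eps^2\quad(j\ge1).
\]

Suppose that $Y(t,x)$ is $\filt_t$-measurable and $\E[Y(t,x)\mid\filt_{t-\tau_j}]=0$. Then values of $Y$ at times more than $\tau_j$ apart are orthogonal, and so
\begin{equation}\label{eq:decor}
\|(\A_jY)^2\|\le2\theta\|Y^2\|.
\end{equation}
Apply this to $Y=v-Z_{\tau_j}$, and interpolate with the fourth moment when $p=3$. Then use \eqref{eq:I2} and Jensen's inequality to bound $Z_{\tau_j}-\A_jZ_{\tau_j}$. We obtain
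\begin{equation}\label{eq:block}
\big\||Z_{\tau_j}-V_j|^p\big\|\le C\gamma^p\LL^3a,\qquad p=2,3.
\end{equation}
Together with \eqref{eq:I1}, this gives
\begin{equation}\label{eq:steps}
\big\||V_j-V_{j+1}|^3\big\|\le C\gamma^{3/2}\LL^3a,\qquad\|(V_J-\bar v)^2\|\le C\gamma^2\LL^3a,\qquad\|V_J^2\|=o(a).
\end{equation}

\begin{proposition}[Sum rule]\label{pr:sum}
For $0\le j\le J$,
\[
\big\|\A_j(v^2)-V_j^2-q_jM_j\big\|\le C\gamma^2\LL^3a.
\]
\end{proposition}
\begin{proof}
The case $j=0$ is trivial. Let $j\ge1$, $\tau=\tau_j$ and $\ell=\ell_j$. Write
\[
v^2=Z_\tau^2+\int_0^\tau\Gamma_r\,\dd r+Y.
\]
Then $\E[Y\mid\filt_{t-\tau}]=0$ and $\|Y^2\|\le Ca\LL$. By \eqref{eq:decor}, $\|\A_jY\|\le C\gamma^2a$. Next,
\[
\A_j(Z_\tau^2)-V_j^2=\A_j(Z_\tau-V_j)^2+2V_j\,\A_j(Z_\tau-v),
\]
which has norm at most $C\gamma^2\LL^3a$ by \eqref{eq:block} and \eqref{eq:decor}.

It remains to treat $\int_0^\tau\Gamma_r\,\dd r$. By \eqref{eq:G1}, the range $r\le\eps^2$ contributes at most $C\gamma^2\LL a$. By \eqref{eq:G2}, the rest can be replaced by $\int_{\eps^2}^\tau\frac{\gamma^2}{4\pi r}P_{r/2}\Sigma_{t-r}\,\dd r$ with error $C\gamma^2a$.

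Shifting a box by $(r,y)$ changes a fraction at most $C(r/\ell^2+|y|/\ell)$ of it. By the Cauchy--Schwarz inequality,
\[
\big\|\A_j[\Sigma(\cdot-r,\cdot-y)]-M_j\big\|\le C(r/\ell^2+|y|/\ell)^{1/2}\|\Sigma^2\|^{1/2}.
\]
For $r\le\tau$, the average of this bound against $G_{r/2}(y)\,\dd y$ is at most $C\theta^{1/4}$. Finally, $\int_{\eps^2}^\tau\frac{\gamma^2}{4\pi r}\dd r=q_j-O(\gamma^2\LL)$.
\end{proof}

The sum rule says that the martingale $(V_j)$ has quadratic variation $M\,\dd q$. This gives an It\^o formula in the scale. Primes denote derivatives in $z$.

\begin{lemma}\label{le:ito}
Let $f(q,z)$ be defined for $q\in[q_j,q_{j+1}]$ and $z\ge0$. It may depend on a $\mathscr G_{j+1}$-measurable parameter. Suppose that $|f''|+|f'''|+|\partial_qf''|\le B$ and $|\partial_q^2f|\le B(z+z^2)$. Then
\[
\A_{j+1}f(q_j,V_j)=\Big[f+d_j\big(\tfrac12f''M_{j+1}-\partial_qf\big)\Big](q_{j+1},V_{j+1})+e_j,
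\]
where $\|e_j\|\le CB\gamma^{3/2}\LL^3a$. For fixed $B$, these errors sum over $j$ to $o(a)$.
\end{lemma}
\begin{proof}
Subtracting the sum rules at levels $j$ and $j+1$ gives
\[
\big\|\A_{j+1}(V_j-V_{j+1})^2-d_jM_{j+1}\big\|\le C\gamma^2\LL^3a.
\]
Expand $f(q_j,\cdot)$ to second order around $V_{j+1}$. The linear term averages to zero, and \eqref{eq:steps} controls the remainder. Passing from $q_j$ to $q_{j+1}$ leaves a further error of at most $CBd_j^2(V_{j+1}+V_{j+1}^2+M_{j+1})$.
\end{proof}

\section{The effective branching rate}\label{s:rate}
The goal of this section is the following statement. By \eqref{eq:ceps}, it contains the first assertion of Theorem~\ref{thm:sbm}.

\begin{proposition}\label{pr:main}
We have $c_\eps\asymp1$ and $\|M_J-c_\eps V_J\|=o(a)$.
\end{proposition}

\subsection{Local equilibrium}
We begin with a form of the classical Yamada--Watanabe argument. Here $\eps$ is fixed.

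\begin{lemma}\label{le:tanaka}
Let $v,v'$ solve the equation in \eqref{eq:v} for times $s\ge t_0$, with the same noise and with bounded moments. Put $w=v-v'$ and $g=\gamma(\sigma_\eps(v)-\sigma_\eps(v'))/w$, with $g=0$ where $w=0$. Then $|g|\le\Lip(\sigma)$, and there is a nonnegative adapted random measure $\mathfrak a$, without atoms in time, such that weakly
\begin{equation}\label{eq:tanaka}
\partial_sw_\pm=\tfrac12\Delta w_\pm+g\,w_\pm\,\dd W_{\phi^\eps}-\mathfrak a.
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi_n\in C^2$ vanish on $(-\infty,0]$, with $\psi_n'=1$ on $[1/n,\infty)$ and $0\le\psi_n''\le2n$. Let $w^\delta$ be a spatial mollification of $w$. Apply It\^o's formula to $\psi_n(w^\delta)$, use
\[
\psi_n'(w^\delta)\Delta w^\delta=\Delta\psi_n(w^\delta)-\psi_n''(w^\delta)|\nabla w^\delta|^2,
\]
and integrate against a test function. Send $\delta\to0$ and then $n\to\infty$. The It\^o correction tends to zero, because $\psi_n''(w)w^2\le2/n$. All the other terms, except the one with $\frac12\psi_n''|\nabla w^\delta|^2$, converge to the terms of \eqref{eq:tanaka} for $w_+$.

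So this nonnegative term also converges, and its limit defines $\mathfrak a$. It has no atoms in time because the other terms are continuous. The equation for $w_-=w_+-w$ follows by subtraction.
\end{proof}

Let $v^z$ be the solution with constant initial condition $z$, and put
\[
F_j(z)=\E v^z(\tau_j,0)^2.
\]
By \eqref{eq:tanaka}, $v^z\le v^{z'}$ for $z\le z'$. Hence $F_j$ is nondecreasing and $\E|v^z-v^{z'}|=|z-z'|$. With \eqref{eq:abs}, this gives $|F_j(z)-F_j(z')|\le C|z-z'|^{1/2}$ on $[0,2]$. The function $F_j$ does not depend on the initial condition in \eqref{eq:v}.

\begin{proposition}\label{pr:local}
Let $j=j(\eps)$ satisfy $q_j\ge\frac12$. For each fixed $\delta\in(0,\frac12)$,
\[
\big\|\big(\A_j(v^2)-F_j(V_j)\big)\1_{2\delta\le V_j\le1}\big\|=o(a).
\]
\end{proposition}
\begin{proof}
Write $\tau=\tau_j\ge\theta\eps$ and $B=\{\delta\le Z_\tau\le2\}$, so that $\|\1_B\|\le Ca/\delta$. Times $t<\tau$ contribute $o(a)$ by \eqref{eq:abs}, and we ignore them.

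Fix $(t,x)$ and put $t_0=t-\tau$. Let $v'$ be the solution started at time $t_0$ from the constant $z=Z_\tau(t,x)\wedge2$, which is $\filt_{t_0}$-measurable. Let $w=v-v'$. We will show that $w(t,x)$ is small on $B$.

\emph{Step 1: the parts $w_+$ and $w_-$ are segregated.} For $t_0+r\le s\le t$, define the following functions of $(s,y)$:
\begin{align*}
\Pi_r&=P_rw_+(s-r,\cdot)(y)\cdot P_rw_-(s-r,\cdot)(y),\\
Q_r&=\int_{s-r}^s\!\int G_{s-s'}(y-y')\,\mathfrak a(\dd s',\dd y'),\\
\Omega_r&=\iint G_r(y-y_1)G_r(y-y_2)R^\eps(y_1-y_2)\,w_+(s-r,y_1)\,w_-(s-r,y_2)\,\dd y_1\dd y_2.
\end{align*}
By \eqref{eq:tanaka}, the two factors of $\Pi_r$ are nonnegative supermartingales as $r$ decreases. They have the same compensator, whose total increment is $Q_r$. Their covariation has density at least $-\Lip(\sigma)^2\Omega_r$, and their product vanishes at $r=0$.

Since $|gw|\le\gamma(\sigma_\eps(v)+\sigma_\eps(v'))$, the bounds \eqref{eq:G1} and \eqref{eq:abs} show that their martingale parts have bounded moments of all orders. The same is then true of their suprema and of $Q_r$. It\^o's product rule and the Cauchy--Schwarz inequality give
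\begin{equation}\label{eq:product}
\E\Pi_r\le C(\E Q_r)^{1/2}+C\int_0^r\E\Omega_{r'}\,\dd r'.
\end{equation}

Let $\omega(y)=\tau^{-1}e^{-|y-x|/\sqrt\tau}$. Then $c\,\omega\le P_r\omega\le C\omega$ for $r\le\tau$. For a field $Y$, write
\[
[Y]_r=\frac1\tau\int_{t_0+r}^t\int\omega(y)\,\E Y(s,y)\,\dd y\,\dd s.
\]
Testing \eqref{eq:tanaka} with $P_{t-s}\omega$ shows that $\E\int_{t_0}^t\!\int\omega\,\dd\mathfrak a\le C$. Hence $[Q_r]_r\le Cr/\tau$, and \eqref{eq:product} yields
\begin{equation}\label{eq:product2}
[\Pi_r]_r\le C(r/\tau)^{1/2}+C\int_0^r[\Omega_{r'}]_{r'}\,\dd r'.
\end{equation}
Since $R^\eps\le C\eps^{-2}$, we have $\Omega_r\le C\eps^{-2}\Pi_r$. Gronwall's lemma gives $[\Pi_r]_r\le C\eps/\sqrt\tau$ for $r\le\eps^2$.

For $\eps^2\le r\le\tau$, use the two bounds
\begin{gather*}
\int\omega(y)G_r(y-y_1)G_r(y-y_2)\,\dd y\le\frac Cr\,\omega(y_1),\\
\omega(y_1)R^\eps(y_1-y_2)\le C\int\omega(y)G_{\eps^2}(y-y_1)G_{\eps^2}(y-y_2)\,\dd y.
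\end{gather*}
They imply $[\Omega_r]_r\le Cr^{-1}[\Pi_{\eps^2}]_{\eps^2}$. From now on take $r=\theta\tau$. Then \eqref{eq:product2} gives
\begin{equation}\label{eq:segregated}
[\Pi_r]_r\le C\theta^{1/2}+C\,\frac{\eps\log\eps^{-1}}{\sqrt\tau}\le C\theta^{1/2}.
\end{equation}

\emph{Step 2: the difference is small.} We have
\[
P_r|w|=|P_rw|+2\min(P_rw_+,P_rw_-)\le|P_rw|+2\Pi_r^{1/2}.
\]
By \eqref{eq:tanaka}, $\E[|w(t,x)|\mid\filt_{s-r}]\le P_{t-s}P_r|w_{s-r}|(x)$. Average this over $s\in[t_0+r,t_0+\tau/2]$, where $G_{t-s}(x-\cdot)\le C\omega$. With \eqref{eq:segregated} we obtain
\[
\E\big[\1_{B}(t,x)|w(t,x)|\big]\le C\theta^{1/4}+C\big[\1_B(t,x)\,|P_rw_{s-r}(y)|\big]_r.
\]
On $B$,
\[
P_rw_{s-r}(y)=\big(Z_r(s,y)-Z_\tau(t,x)\big)-\big(P_rv'_{s-r}(y)-z\big).
\]
By \eqref{eq:G1} and \eqref{eq:abs}, the second bracket has conditional second moment at most $C\gamma^2\LL$ given $\filt_{t_0}$. For the first, apply \eqref{eq:I1}, and \eqref{eq:I2} with $\ell=\sqrt\tau+|x-y|$. Its square, averaged over $(s,y)$ as above, has norm at most $C\gamma^2\LL^2a$ as a field of $(t,x)$.

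Since $\|\1_B\|\le Ca/\delta$, the Cauchy--Schwarz inequality shows that the field $(t,x)\mapsto\1_B|w(t,x)|$ has norm $o(a)$.

\emph{Step 3: conclusion.} Put $Y=\E[v^2\mid\filt_{t-\tau}]$. On $B$ we have $\E[v'(t,x)^2\mid\filt_{t_0}]=F_j(Z_\tau)$. Therefore
\[
\|\1_B(Y-F_j(Z_\tau))\|\le\|\1_Bw\|^{1/2}\,\|\1_B(v+v')^3\|^{1/2}=o(a).
\]
By \eqref{eq:decor}, $\|\A_j(v^2-Y)\|=o(a)$.

The set $B'=\{2\delta\le V_j\le1\}$ is $\mathscr G_j$-measurable, and $\|\1_{B'}\|\le Ca/\delta$. By \eqref{eq:block} we have $\|\1_{B'\setminus B}\|=o(a)$. Since $\|Y^2\|\le Ca$, also $\|(1+Y)\1_{B'\setminus B}\|=o(a)$. Finally, \eqref{eq:block} and the H\"older continuity of $F_j$ give $\|\1_{B\cap B'}(F_j(Z_\tau)-F_j(V_j))\|=o(a)$. Averaging over boxes completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:main}}
Take any sequence $\eps\to0$ and any squares $\square=\square_\eps$. Define the measures
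\[
\nn=a^{-1}\mm_\square,\qquad\hn=v\cdot\nn.
\]
The size-biased measure $\hn$ has mass at most $T$. Let $\nn_\flat,\hn_\flat$ be the same measures for $u_\flat^\eps$ with $T=1$. Then $\hn_\flat$ has mass one, and $c_\eps=\nn_\flat(\Sigma_\flat)$.

It suffices to find a subsequence and a number $c\in(0,\infty)$ such that $c_\eps\to c$ and $\nn|M_J-cV_J|\to0$. Steps 1 and 2 are carried out for both solutions, along the same subsequences.

\emph{Step 1: the branching rate is a martingale.} Put $Y_j=\A_j(v^2)/V_j$, with $Y_j=0$ where $V_j=0$. Under $\hn$, this is the conditional expectation of $v$ given $\mathscr G_j$. By Lemma~\ref{le:moments}, $\hn(Y_j^3)\le C$.

By the sum rule and \eqref{eq:steps}, uniformly in $j$,
\begin{equation}\label{eq:palm}
\hn(V_j)=\nn(V_j^2)\le C(1-q_j)+o(1),\qquad\nn|M_j-V_jY_j|\le C(1-q_j)+o(1).
\end{equation}
On $\{Y_j\le\delta/2\}$, the conditional $\hn$-probability of $\{v\le\delta\}$ is at least $\frac12$. So Lemma~\ref{le:small} gives
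\begin{equation}\label{eq:positive}
\limsup_{\eps\to0}\ \max_j\ \hn\{Y_j\le\delta/2\}\le C\delta^\kappa.
\end{equation}

For $s\in(0,\frac12)$, let $j(s)$ be an index with $q_{j(s)}$ closest to $1-s$. Write $Y^s=Y_{j(s)}$ and $V^s=V_{j(s)}$. Pass to a subsequence along which $\hn((Y^s)^2)\to\mathsf y(s)$ for all rational $s$. The function $\mathsf y$ is bounded and nondecreasing, and
\[
\hn\big((Y^s-Y^{s'})^2\big)\to\mathsf y(s)-\mathsf y(s')\qquad\text{for }s'<s.
\]

\emph{Step 2: the local density has a gamma law.} Fix rational $s'<s$, a number $\beta\ge0$, and $\chi\in C_c^1([0,\infty))$. With $y=Y^{s'}$, define
\[
f(q,z)=\chi(y)\,z\,p(q)^2e^{-\beta p(q)z/s},\qquad p(q)=\Big(1+\frac{\beta y(q-q_{j(s)})}{2s}\Big)^{-1}.
\]
Then $\partial_qf=\frac12yzf''$ and $|f''|\le C/s$ for $q\ge q_{j(s)}$. Here and below, constants may depend on $\beta$ and $\chi$. Apply Lemma~\ref{le:ito} for $j(s)\le j<j(s')$ and integrate against $\nn$. With \eqref{eq:palm} we get
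\begin{align*}
\big|\nn f(q_{j(s)},V^s)-\nn f(q_{j(s')},V^{s'})\big|&\le C\max_{j(s)\le j\le j(s')}\nn|M_j-yV_j|+o(1)\\
&\le Cs+C\,\hn|Y^s-Y^{s'}|+o(1).
\end{align*}
The first integral on the left is $\hn[\chi(y)e^{-\beta V^s/s}]$. Since $\hn(V^{s'})\le Cs'+o(1)$, the second equals $\hn[\chi(y)(1+\beta y/2)^{-2}]$ up to $Cs'/s+o(1)$. Therefore
\[
\limsup_{\eps\to0}\Big|\hn\Big[\chi(Y^s)\Big(e^{-\beta V^s/s}-\big(1+\tfrac12\beta Y^s\big)^{-2}\Big)\Big]\Big|\le C\Big(s+\frac{s'}s+\sqrt{\mathsf y(s)-\mathsf y(s')}\Big).
\]
For $s=1/k$ and $s'=1/k^2$, the right side tends to zero as $k\to\infty$.

We now choose a further subsequence $\eps_k$, decreasing fast enough, and work with $s=1/k$ and $\eps=\eps_k$. We use a countable dense family of pairs $(\beta,\chi)$. By Step 1, the $\hn$-laws of $(Y^s,V^s/s)$ are tight, so we may assume that they converge weakly. The limit is the law of
\begin{equation}\label{eq:gamma}
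(Y,\tfrac12Y\mathsf G).
\end{equation}
Here $Y$ is distributed according to a finite measure $\mathbf p$, and $\mathsf G$ is independent of $Y$ with density $xe^{-x}$ on $(0,\infty)$. By \eqref{eq:positive}, $\mathbf p(\{0\})=0$. For the flat solution we obtain a probability measure $\mathbf p_\flat$ in the same way.

By Proposition~\ref{pr:local}, we may also arrange the following for both solutions. Outside a set of size-biased measure at most $1/k$,
\begin{equation}\label{eq:almostmono}
\big|Y^sV^s/s-F_{j(s)}(V^s)/s\big|\le1/k\qquad\text{whenever }1/k\le V^s/s\le k.
\end{equation}

\emph{Step 3: monotonicity.} Take independent samples $(y_1,z_1)$ and $(y_2,z_2)$ of $(Y^s,V^s/s)$, each from either of the two solutions. The function $F_{j(s)}$ is nondecreasing and is the same for both. By \eqref{eq:almostmono}, for every $\eta>0$ the measure of the open set
\[
\{\eta<z_1<z_2<1/\eta,\quad y_1z_1>y_2z_2+\eta\}
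\]
tends to zero. So the product of the limit laws does not charge $\{0<z_1<z_2,\ y_1z_1>y_2z_2\}$.

If $y_1>y_2>0$, the section of this set is open and nonempty. By \eqref{eq:gamma}, it has positive conditional measure. Hence $y_1\le y_2$ almost everywhere in the limit, and by symmetry $y_1=y_2$. Taking both samples from the flat solution shows that $\mathbf p_\flat=\delta_c$ for some $c\in(0,\infty)$. Taking one from each solution shows that $\mathbf p$ is a multiple of $\delta_c$.

\emph{Step 4: conclusion.} The third moment bound now gives $\hn|Y^s-c|\to0$. Since $Y_J$ is a conditional expectation of $Y^s$, also $\hn|Y_J-c|\to0$. By \eqref{eq:palm},
\[
\nn|M_J-cV_J|\le\nn|M_J-V_JY_J|+\hn|Y_J-c|\to0.
\]
For the flat solution this gives $c_\eps=\nn_\flat(M_J)\to c$. \qed

\section{Proof of Theorems~\ref{thm:sbm} and~\ref{thm:other}}\label{s:limits}
Call a function $\psi$ on $[0,T]\times\R^2$ \emph{admissible} if it is $C^1$ except at finitely many times and $|\psi|+|\partial_t\psi|+|\nabla\psi|\le Ce^{-|x|}$. The functions $\1_{t<t_i}P_{t_i-t}g_i$ are admissible. So is the solution $\Psi$ of \eqref{eq:loglaplace}, as one sees by differentiating the equation and using $\Psi\ge0$. Put
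\[
\mathcal N^\psi_t=\gamma\int_0^t\!\!\int\psi\,\sigma_\eps(v)\,\dd W_{\phi^\eps}.
\]

\begin{lemma}\label{le:qv}
Let $\psi$ be admissible. Let $\xi(t)$ be a random process with $|\xi|\le1$ and $\int_0^T\E|\xi-\A_J\xi|^2\dd t\le C\theta^2$. Then
\[
\E\Big|\int_0^T\xi(t)\Big(\dd\langle\mathcal N^\psi\rangle_t-c_\eps\gamma^2\langle v_t,\psi_t^2\rangle\,\dd t\Big)\Big|=o(\gamma^2a).
\]
In particular, this holds for $\xi=\1_{[0,t]}$.
\end{lemma}
\begin{proof}
We have $|K(\psi\sigma_\eps(v))-\psi S|\le C\eps e^{-|x|}S$. So $\dd\langle\mathcal N^\psi\rangle_t$ can be replaced by $\gamma^2\langle\Sigma_t,\psi_t^2\rangle\,\dd t$, with error $O(\eps\gamma^2a)$. Put $Y=\Sigma-c_\eps v$ and $\varphi=\xi\psi^2$. Then
\[
\iint\varphi Y=\iint\varphi\,\A_JY+\iint(\varphi-\A_J\varphi)Y.
\]
By Proposition~\ref{pr:main}, the first term is $o(a)$ in $L^1$. Applying the Cauchy--Schwarz inequality on each unit square, the second is at most $C\theta\|Y^2\|^{1/2}=o(a)$ in $L^1$.
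\end{proof}

\subsection{Laplace functionals}
Suppose that $m_\eps\le Cb_\eps$, that is, $a\le C\gamma^2$. By \eqref{eq:ceps}, $X^\eps=v/(c_\eps\gamma^2)$. Put $\mathcal M^\psi=\mathcal N^\psi/(c_\eps\gamma^2)$, and consider the continuous nonnegative process
\[
\Theta_t=\langle X_t^\eps,\Psi_t\rangle+\sum_{t_i\le t}\langle X^\eps_{t_i},g_i\rangle.
\]
By \eqref{eq:loglaplace}, $\dd\Theta=\frac12\langle X^\eps,\Psi^2\rangle\,\dd t+\dd\mathcal M^\Psi$. Both $\int_0^T\langle X^\eps,\Psi^2\rangle\,\dd t$ and $\langle\mathcal M^\Psi\rangle_T$ have expectation at most $Ca/\gamma^2\le C$.

Let $\xi=e^{-\Theta}$. Its oscillation on an interval is bounded by $1$ and by the oscillation of $\Theta$. By Doob's inequality, the expected squared oscillations of $\xi$ over the dyadic intervals of length $\ell_J^2$ sum to at most $C$. So Lemma~\ref{le:qv} applies to $\xi$. It\^o's formula gives
\[
\E\xi(T)-\xi(0)=\frac12\E\int_0^T\xi\big(\dd\langle\mathcal M^\Psi\rangle-\langle X^\eps,\Psi^2\rangle\,\dd t\big)=o(a/\gamma^2).
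\]
In other words,
\begin{equation}\label{eq:laplace}
\E\exp\Big(-\sum_i\langle X^\eps_{t_i},g_i\rangle\Big)=\exp\Big(-\frac{m_\eps}{b_\eps}\langle\mu,\Psi_0\rangle\Big)+o\Big(\frac{m_\eps}{b_\eps}\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sbm}]
Since $b_\eps\asymp\gamma^2\lambda_\eps$, the density $m_\eps$ satisfies our standing assumptions. Formula \eqref{eq:laplace} gives convergence of the finite-dimensional distributions.

For tightness it is enough to treat $\langle X^\eps,g\rangle$ with $g\in C_c^\infty$, by \cite[Theorem~16.27]{Kal}. We have
\[
\langle X_t^\eps,g\rangle=\langle X_0^\eps,g\rangle+\frac12\int_0^t\langle X^\eps_s,\Delta g\rangle\,\dd s+\mathcal M^g_t.
\]
By Doob's inequality, $\sup_t\langle X_t^\eps,|g|\rangle$ is bounded in $L^1$ for every such $g$. So the drift term and $\int_0^t\langle X^\eps_s,g^2\rangle\,\dd s$ are Lipschitz in $t$ with tight constants.

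By Lemma~\ref{le:qv}, the difference between the latter process and $\langle\mathcal M^g\rangle_t$ tends to zero in probability for each $t$. Both are nondecreasing, so the convergence is uniform in $t$. Hence $\langle\mathcal M^g\rangle$ is tight in $C([0,T])$. As a time-changed Brownian motion, so is $\mathcal M^g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:other}]
In case (ii), the second assertion follows from \eqref{eq:laplace}. For the first, we may assume $g\ge0$. Fix $n\ge1$. Once $b_\eps/m_\eps\ge n$, concavity gives
\[
\E\big[1-e^{-\langle u_t^\eps,g\rangle/m_\eps}\big]\le\frac{b_\eps}{nm_\eps}\E\big[1-e^{-n\langle X^\eps_t,g\rangle}\big].
\]
The solution of \eqref{eq:loglaplace} with datum $ng$ at time $t$ satisfies $\Psi_0\le\min(nP_tg,2/t)$. So the limit of the right side is at most $\int\min(P_tg,2/(nt))$, which tends to zero as $n\to\infty$.

In case (i) we have $a/\gamma^2\to\infty$, and the field under study is $U^\eps=(v-\bar v)/(\gamma\sqrt{c_\eps a})$. If $|f|\le Ce^{-|x|}$, then It\^o's isometry and $\|\Sigma\|\le Ca$ give
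\begin{equation}\label{eq:variance}
\sup_{t\le T}\E\langle v_t-\bar v_t,f\rangle^2\le C\gamma^2a=o(a^2).
\end{equation}
Combined with Lemma~\ref{le:qv}, this shows that for admissible $\psi$ and each $t$,
\[
\frac{\langle\mathcal N^\psi\rangle_t}{c_\eps\gamma^2a}\to\int_0^t\!\!\int\psi^2P_s\mu\,\dd x\,\dd s\quad\text{in probability}.
\]
By the martingale central limit theorem \cite[Theorem~VIII.3.11]{JS}, $\mathcal N^\psi/(\gamma\sqrt{c_\eps a})$ converges in law to the continuous Gaussian martingale with this variance.

Taking $\psi=\sum_i\1_{t<t_i}P_{t_i-t}g_i$, with $g_i$ of either sign, identifies the finite-dimensional distributions. For tightness, write
\[
\langle U^\eps_t,g\rangle=\frac{\mathcal N^g_t}{\gamma\sqrt{c_\eps a}}+\frac12\int_0^t\langle U^\eps_s,\Delta g\rangle\,\dd s.
\]
The first term converges in law. By \eqref{eq:variance}, the second is bounded in $L^2(\Omega;H^1([0,T]))$.
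\end{proof}

\section{Proof of Theorem~\ref{thm:rate}}\label{s:exact}
Assume now that $\sigma$ is regularly varying with index $\rho\in[0,1)$, and put
\[
\alpha=2\rho,\qquad\nu=\frac1{2-\alpha},\qquad\varpi=(\alpha-1)\nu.
\]
By \eqref{eq:ceps}, we must show that $c_\eps\to h'(0)$. We compare $M_j$ with a self-similar solution of \eqref{eq:flow}.

\subsection{The self-similar solution}
\begin{lemma}\label{le:ode}
Problem \eqref{eq:ode} has a unique solution $h$. The functions $h''$, $h'''$ and $yh'''$ are bounded. If $\alpha\ge1$, then $0\le h''\le2\varpi$ and $h\ge y^\alpha$. If $\alpha<1$, then $h''<0$ and $h\le y^\alpha$.
\end{lemma}
\begin{proof}
Put $p=yh'/h$ and $r=y^2/h$, and let dots denote derivatives in $\log y$. The equation says that $h''=2\nu(\alpha-p)$, or equivalently
\[
\dot p=p(1-p)+2\nu r(\alpha-p),\qquad\dot r=r(2-p).
\]
The conditions at $y=0$ force $(p,r)\to(1,0)$ as $\log y\to-\infty$. This point is a saddle with eigenvalues $\pm1$. So the trajectory must be the branch of the unstable manifold in $\{r>0\}$, on which $p=1+\varpi r+O(r^2)$.

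If $\alpha=1$, then $p\equiv1$ on this branch. Otherwise the branch enters the open strip between $p=1$ and $p=\alpha$. It stays there, by the sign of $\dot p$ on the two edges; for $\alpha=0$ the edge $p=0$ is invariant. Hence $r$ exists globally and grows exponentially in $\log y$.

The quantity $e=r(p-\alpha)$ satisfies
\[
\dot e=r\big[(2-p)(p-\alpha)+p(1-p)-2\nu e\big],
\]
so it is bounded. Define $h=y^2/r$. Then $p-1$ is integrable at $\log y=-\infty$, and $p-\alpha$ is integrable at $+\infty$. So $h/y$ has a positive finite limit at $0$, and $h/y^\alpha$ has one at $\infty$. Exactly one translation in $\log y$ makes the second limit equal to $1$.

Finally, $h'''=-2\nu\dot p/y$, where $\dot p=p(1-p)-2\nu e$ is bounded and is $O(y)$ near $0$. The inequalities follow from the position of $p$ between $1$ and $\alpha$, since $p-\alpha$ is the logarithmic derivative of $h/y^\alpha$.
\end{proof}

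The function $\bar H(q,z)=q^{\alpha\nu}h(zq^{-\nu})$ solves \eqref{eq:flow}, and $\bar H''=q^{-1}h''(zq^{-\nu})$. Also $h(z)\le C(z+z^2)$ and $|h(z)-h'(0)z|\le Cz^2$.

\subsection{The smallest scale}
\begin{lemma}\label{le:terminal}
Fix $\delta\in(0,\frac12]$. Then $\|(\Sigma-v^\alpha)\1_{v\ge\delta}\|=o(a)$. Moreover, for small $\eps$ and with $C$ independent of $\delta$,
\begin{equation}\label{eq:lowS}
S\le C\delta^\rho+C_\delta O\ \text{ on }\{v<\delta\},\qquad\|\Sigma\1_{v<\delta}\|\le C\delta^\rho a+o(a).
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{le:moments} and the Cauchy--Schwarz inequality, $\|(\Sigma+v^\alpha)\1_{v>\Lambda}\|\le Ca/\Lambda$ for $\Lambda\ge1$.

Regular variation means that $\sigma_\eps(z)\to z^\rho$ locally uniformly on $(0,\infty)$ \cite[Theorem~1.5.2]{BGT}. Fix $\eta\in(0,1)$. With \eqref{eq:sigma}, for small $\eps$ we get
\[
|\sigma_\eps(z')-z^\rho|\le\eta+C_{\eta,\delta,\Lambda}|z'-z|\qquad\text{for }z\in[\delta,\Lambda],\ z'\ge0.
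\]
So $|S-v^\rho|\le\eta+C_{\eta,\delta,\Lambda}O$ on $\{\delta\le v\le\Lambda\}$. This set has measure at most $Ca/\delta$, and $\|O^2\|=o(a)$. Let $\eps\to0$, then $\eta\to0$, then $\Lambda\to\infty$. This proves the first assertion.

By \eqref{eq:H}, $\sup_{z\le2\delta}\sigma_\eps(z)\le C\sigma_\eps(2\delta)\le C\delta^\rho$ for small $\eps$. With \eqref{eq:sigma}, this gives the first bound in \eqref{eq:lowS}. Thus on $\{v<\delta\}$, either $S\le2C\delta^\rho$ or $S\le2C_\delta O$. Lemma~\ref{le:weak} gives the second bound.
\end{proof}

\subsection{Barriers}
Fix $\zeta\in[\frac12,2]\setminus\{1\}$, and let $\pm$ denote the sign of $\zeta-1$. For $\eta\in(0,1)$, put
\[
H(q,z)=\zeta\bar H(\zeta q+\eta,z),\qquad D_j=\pm\big(M_j-H(q_j,V_j)\big).
\]
We claim that
\begin{equation}\label{eq:barrier}
\lim_{\eta\to0}\limsup_{\eps\to0}a^{-1}\|(D_J)_+\|=0.
\end{equation}

This implies the theorem. Indeed,
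\[
|H(q_J,z)-h(z)|\le C(|\zeta-1|+\eta+1-q_J)(z+z^2).
\]
Letting $\zeta\to1$ from both sides gives $\|M_J-h(V_J)\|=o(a)$. Since $\|V_J^2\|=o(a)$, we get $\|M_J-h'(0)V_J\|=o(a)$. For the flat solution, this says that $c_\eps\to h'(0)$.

To prove \eqref{eq:barrier}, note that $H$ solves \eqref{eq:flow}. By Lemma~\ref{le:ode}, it satisfies the hypotheses of Lemma~\ref{le:ito}, with $B$ depending on $\eta$. Since $\A_{j+1}M_j=M_{j+1}$, that lemma gives
\begin{equation}\label{eq:recursion}
\big(1-\tfrac12d_jH''(q_{j+1},V_{j+1})\big)(D_{j+1})_+\le\A_{j+1}(D_j)_++|e_j|,\qquad\sum_j\|e_j\|=o(a).
\end{equation}
We have $\frac12H''\le\zeta\varpi_+/(\zeta q+\eta)$. Iterating \eqref{eq:recursion} yields
\begin{equation}\label{eq:amplify}
\|(D_J)_+\|\le C\eta^{-\varpi_+}\|(D_0)_+\|+o(a).
\end{equation}

Choose $\Lambda\ge1$ such that $\pm(\zeta h(y)-y^\alpha)\ge0$ for $y\ge\Lambda$. Then
\begin{equation}\label{eq:order}
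\pm\big(H(0,z)-z^\alpha\big)\ge0
\end{equation}
for $z\ge\Lambda\eta^\nu$, and $H(0,z)\le C_\Lambda\eta^\varpi z$ for smaller $z$. Suppose that $\delta\le\min(\frac12,\Lambda\eta^\nu)$ and that \eqref{eq:order} holds for all $z\ge\delta$. Then Lemmas~\ref{le:small} and~\ref{le:terminal} give
\begin{equation}\label{eq:start}
\limsup_{\eps\to0}a^{-1}\|(D_0)_+\|\le\begin{cases}C\delta^\rho&\text{if }\zeta>1,\\ C_\Lambda\eta^\varpi\delta^\kappa&\text{if }\zeta<1.\end{cases}
\end{equation}
There are four cases.

\emph{Case 1: $\zeta>1$ and $\alpha\ge1$, or $\zeta<1$ and $\alpha\le1$.} By Lemma~\ref{le:ode}, \eqref{eq:order} holds for all $z>0$. Letting $\delta\to0$ in \eqref{eq:start} gives $\|(D_0)_+\|=o(a)$, and \eqref{eq:barrier} follows from \eqref{eq:amplify}.

\emph{Case 2: $\zeta<1$ and $\alpha>1$.} Take $\delta=\Lambda\eta^\nu$. The powers $\eta^{\pm\varpi}$ in \eqref{eq:amplify} and \eqref{eq:start} cancel. What remains is $C_\Lambda\delta^\kappa$, which tends to zero with $\eta$.

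\emph{Case 3: $\zeta>1$ and $0<\alpha<1$.} Take $\delta=\Lambda\eta^\nu$. Now $\varpi_+=0$, and $C\delta^\rho$ tends to zero with $\eta$.

\emph{Case 4: $\zeta>1$ and $\alpha=0$.} Here we use the strict concavity of $H$. Put $\delta=\sqrt\eta/2$ and
\[
B_j=\{V_j\ge\Lambda\sqrt{\zeta q_j+\eta}\}.
\]
On $B_j$ we have $H(q_j,V_j)\ge1$ and $V_j\ge2\delta$. By Lemma~\ref{le:terminal}, $\Sigma\le1+C\1_{v<\delta}+e$, where $\|e\|=o(a)$ and $C$ does not depend on $\delta$. Chebyshev's inequality inside a box gives, on $B_j$,
\[
D_j\le C\,\frac{\A_j(v^2)-V_j^2}{V_j^2}+\A_j|e|.
\]
By the sum rule, $\|(D_j)_+\1_{B_j}\|\le C_1\Lambda^{-2}a+o(a)$ uniformly in $j$. The constant $C_1$ does not depend on $\Lambda$ or $\eta$.

We have $H''\le0$ everywhere. Off $B_j$,
\[
-\tfrac12H''(q_j,V_j)\ge k(q_j),\qquad k(q)=\frac{c_\Lambda\zeta}{\zeta q+\eta},\qquad c_\Lambda=\tfrac12\min_{[0,\Lambda]}(-h'')>0.
\]
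Put $x_j=(\|(D_j)_+\|-C_1\Lambda^{-2}a)_+$. Then \eqref{eq:recursion} implies
\[
\big(1+d_jk(q_{j+1})\big)x_{j+1}\le x_j+\|e_j\|+d_j\,o(a).
\]
Since $x_0\le\|\Sigma\|\le Ca$, we obtain
\[
\|(D_J)_+\|\le C_1\Lambda^{-2}a+C\eta^{c_\Lambda}a+o(a).
\]
Let $\eps\to0$, then $\eta\to0$, then $\Lambda\to\infty$. This proves \eqref{eq:barrier} in the last case, and completes the proof of Theorem~\ref{thm:rate}. \qed

\begin{thebibliography}{99}
\bibitem{BCGH} J.-B. Baillon, Ph. Cl\'ement, A. Greven and F. den Hollander, On the attracting orbit of a non-linear transformation arising from renormalization of hierarchically interacting diffusions. II. The non-compact case, \emph{J. Funct. Anal.} 146 (1997).
\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels, \emph{Regular Variation}, Cambridge University Press, 1987.
\bibitem{Bur} D. L. Burkholder, Martingale transforms, \emph{Ann. Math. Statist.} 37 (1966).
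\bibitem{CKM} G. Cannizzaro, T. Klose and Q. Moulard, Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension, arXiv:2601.05945.
\bibitem{CMT} G. Cannizzaro, Q. Moulard and F. Toninelli, Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension, arXiv:2501.00344.
\bibitem{CSZ17} F. Caravenna, R. Sun and N. Zygouras, Universality in marginally relevant disordered systems, \emph{Ann. Appl. Probab.} 27 (2017).
\bibitem{CSZ23} F. Caravenna, R. Sun and N. Zygouras, The critical 2d stochastic heat flow, \emph{Invent. Math.} 233 (2023).
\bibitem{CD} B. Castillo and A. Dunlap, Two-dimensional semilinear stochastic heat equations with critical long-range correlations, arXiv:2610.26249.
\bibitem{CDP} J. T. Cox, R. Durrett and E. A. Perkins, Rescaled voter models converge to super-Brownian motion, \emph{Ann. Probab.} 28 (2000).
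\bibitem{CK} J. T. Cox and A. Klenke, Rescaled interacting diffusions converge to super Brownian motion, \emph{Ann. Appl. Probab.} 13 (2003).
\bibitem{Dal} R. C. Dalang, Extending martingale measure stochastic integral with applications to spatially homogeneous S.P.D.E.'s, \emph{Electron. J. Probab.} 4 (1999).
\bibitem{DG93} D. A. Dawson and A. Greven, Multiple time scale analysis of interacting diffusions, \emph{Probab. Theory Related Fields} 95 (1993).
\bibitem{DGr23} A. Dunlap and C. Graham, Renormalization flow for the 2D nonlinear stochastic heat equation: pointwise statistics and universality, arXiv:2308.11850.
\bibitem{DGr24} A. Dunlap and C. Graham, Edwards--Wilkinson fluctuations in subcritical 2D stochastic heat equations, arXiv:2405.09520.
\bibitem{DGu} A. Dunlap and Y. Gu, A forward-backward SDE from the 2D nonlinear stochastic heat equation, \emph{Ann. Probab.} 50 (2022).
\bibitem{DHL} A. Dunlap, M. Hairer and X.-M. Li, A critical stochastic heat equation with long-range noise, preprint, 2025.
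\bibitem{Isc} I. Iscoe, A weighted occupation time for a class of measure-valued branching processes, \emph{Probab. Theory Related Fields} 71 (1986).
\bibitem{JS} J. Jacod and A. N. Shiryaev, \emph{Limit Theorems for Stochastic Processes}, 2nd ed., Springer, 2003.
\bibitem{Kal} O. Kallenberg, \emph{Foundations of Modern Probability}, 2nd ed., Springer, 2002.
\bibitem{Lig} T. M. Liggett, Coupling the simple exclusion process, \emph{Ann. Probab.} 4 (1976).
\bibitem{Per} E. Perkins, Dawson--Watanabe superprocesses and measure-valued diffusions, in Lecture Notes in Math. 1781, Springer, 2002.
\bibitem{Rez} F. Rezakhanlou, Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$, \emph{Comm. Math. Phys.} 140 (1991).
\bibitem{Tao} R. Tao, Gaussian fluctuations of a nonlinear stochastic heat equation in dimension two, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 12 (2024).
\bibitem{Tsa} L.-C. Tsai, Stochastic heat flow by moments, arXiv:2410.14657.
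\end{thebibliography}
\end{document}
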